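\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\eps}{\varepsilon}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
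\newcommand{\ol}[1]{\overline{#1}}

\title{Small points of degenerating normal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the relative Bogomolov conjecture for sections of simple abelian schemes, over bases of any dimension, whose nilpotent orbit along some boundary divisor of toric rank one is non-degenerate. Over curves we allow any toric rank short of total degeneration. As a consequence, Zhang's conjecture on small specializations holds for every abelian variety over $\Qb(t)$ all but at most two of whose fibers are semistable and not tori. This includes the Jacobian of every Lefschetz pencil of curves of genus at least two.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Summary}

The zero locus of an admissible normal function is algebraic. This theorem of Brosnan--Pearlstein \cite{bp} was recovered by Bakker--Brunebarbe--Klingler--Tsimerman \cite{bbkt} from the definability of mixed period maps, and both proofs rest on the approximation of a normal function by its nilpotent orbit. We use the same approximation to attack an arithmetic question about the points where a normal function is close to being torsion.

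Let $S$ be a smooth irreducible quasi-projective variety of dimension $d\geq1$ over $\Qb$. Let $\pi:A\to S$ be an abelian scheme of relative dimension $g$, and $\hat h$ the fiberwise N\'eron--Tate height of a symmetric relatively ample line bundle. A section $P\in A(S)$ is \emph{generating} if it lies in no proper algebraic subgroup of the geometric generic fiber. We say that $P$ has a \emph{height gap} if for some $\eps>0$ the set
\[
\{s\in S(\Qb)\mid \hat h(P(s))<\eps\}
\]
is not Zariski dense in $S$. The relative Bogomolov conjecture of Dimitrov--Gao--Habegger \cite{dgh2} predicts that every generating section has a height gap when $d<g$. It is usually stated for subvarieties of $A$, which become sections after base change. The case of a simple abelian scheme over a curve was conjectured by Zhang \cite{zicm}.

The weaker statement with torsion points in place of small points is the relative Manin--Mumford theorem of Gao--Habegger \cite{gh}, which followed work of Masser--Zannier on curves, see for instance \cite{mz}. The height gap is known for constant abelian varieties by Ullmo \cite{ullmo} and Zhang \cite{zequi}, and for fibered products of elliptic curves by DeMarco--Mavraki \cite{dm} and K\"uhne \cite{k2}. These proofs play two equidistribution statements against each other. They need either to add points lying over different $s$, or several independent line bundles on the fibers, and a general abelian scheme offers neither. The uniform height gaps for families of subvarieties (see \cite{k1} and, recently, \cite{lly}) concern fibers of positive dimension and do not apply to a section. We know of no earlier proof of the conjecture for a non-isotrivial abelian scheme of relative dimension at least two and generic Picard number one.

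Our argument compares the interior of $S$ with its boundary. Over a very small ball in $S(\C)$, a large multiple $nP$ traces out an almost flat disc in the real torus underlying the fiber. Over a typical ball, this disc is about as dense as its size allows. Near a degenerate fiber it is much less dense, because up to an exponentially small error one of its directions lies in the span of the vanishing cycles. We therefore can build a section of a line bundle which is very small along the part of $nP$ near the boundary, at negligible arithmetic cost. The density in the interior prevents this section from vanishing to high order along $nP$. If the nilpotent orbit of $P$ is non-degenerate, enough conjugates of a small point lie near the boundary to contradict the product formula.

The use of an auxiliary section and a zero estimate for Bogomolov-type statements goes back to David--Philippon \cite{dp} and Amoroso--David \cite{ad}. That a degenerate period lattice forces a height to be large is the idea of Masser's matrix lemma \cite{masser}. Our main inputs are the theory of adelic line bundles of Yuan--Zhang \cite{yz}, the height inequality of \cite{dgh1}, K\"uhne's equidistribution theorem \cite{k1}, and the non-divergence theorem of Kleinbock--Margulis \cite{km}.

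\subsection{Results}

Fix an embedding $\Qb\subset\C$. The analytic hypotheses below are needed for this one embedding only. A section is \emph{non-degenerate} if its Betti map is somewhere an immersion. It is \emph{non-degenerate at a boundary point} if the same holds for its nilpotent orbit there (Definition \ref{def nondeg}).

\begin{thm}\label{thm rank one}
Suppose that $d<g$ and that the geometric generic fiber of $A$ is simple. Suppose that $A$ has semi-abelian reduction of toric rank one along a boundary divisor $D$ of a smooth partial compactification of $S$. If $P\in A(S)$ is non-degenerate at a general point of $D$, then $P$ has a height gap.
\end{thm}

Lemma \ref{lem criterion} gives simple sufficient conditions for non-degeneracy in terms of the limit of $P$ along $D$. Over a curve we can drop simplicity and allow larger toric rank.

\begin{thm}\label{thm curves}
Let $S$ be a curve and $P\in A(S)$ a generating section. Suppose that at some point of the completion of $S$ the reduction of $A$ is a semi-abelian variety $G$ which is not a torus. If a multiple of $P$ specializes to a point of $G(\C)$ outside the maximal compact subgroup, then $P$ has a height gap.
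\end{thm}

Both are cases of Theorem \ref{thm main}, which treats boundary strata of any codimension. Over curves of genus at most one, a vanishing theorem (Proposition \ref{prop active}) produces the required boundary point, and no condition on the limit of the section remains.

\begin{thm}\label{thm pencils}
Let $S$ be a curve with smooth completion $\ol S$, and let $g\geq2$. Call a point of $\ol S$ exceptional if the reduction of $A$ there is not semistable or is a torus. Suppose that either
\begin{enumerate}
\item $\ol S=\bP^1$ and there are at most two exceptional points, or
\item $\ol S$ has genus one and there are no exceptional points.
\end{enumerate}
Then for every generating section $P\in A(S)$ there is $\eps>0$ such that $\hat h(P(s))\geq\eps$ for all but finitely many $s\in S(\Qb)$.
\end{thm}

The theorem applies to the Jacobians of any Lefschetz pencil of curves of genus at least two. It also applies to the pencils $y^2=f(x)+t$, where $\deg f\geq 5$ and $f$ has simple critical points with distinct critical values. An example is the pencil $y^2=x^6+x+t$ studied in \cite{mz} in connection with Pell's equation. There is a similar statement over projective spaces.

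\begin{cor}\label{cor projective}
Let $S\subset\bP^d$ be the complement of a non-empty hypersurface. Suppose that $d<g$ and that the geometric generic fiber of $A$ is simple. Suppose that along each component of the hypersurface the reduction of $A$ is an extension of an abelian scheme by a one-dimensional torus, whose extension class is a non-degenerate section of the dual abelian scheme. Then every non-torsion section of $A$ has a height gap.
\end{cor}

We do not prove the relative Bogomolov conjecture in full. The method says nothing about complete bases. Over a curve it cannot use a totally degenerate fiber, or a fiber in which the limit of $P$ lies in the maximal compact subgroup for every embedding.

\subsection{Outline}

In \S2 we describe Betti maps and their nilpotent orbits. In \S3 we show that large multiples of a Betti map become dense at the expected rate in the interior of $S$. In \S4 we recall the arithmetic background, prove a Liouville inequality and state the main theorem. In \S5 we prove the main theorem. In \S6 we prove the vanishing theorem and deduce Theorem \ref{thm pencils} and Corollary \ref{cor projective}.

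\section{Betti maps and nilpotent orbits}

\subsection{The Betti map}\label{sect betti}
(cf. \cite{acz}, \cite[\S2]{dgh1}.)

Let $L$ be a symmetric, rigidified, relatively ample line bundle on $A$. The existence of a height gap does not depend on $L$, and is unaffected by replacing $P$ by a non-zero multiple or $S$ by a generically finite cover.

Let $\cH_\Z$ be the local system of first homology groups of the fibers, $H_\Z$ its stalk and $\langle\,,\rangle$ the polarization form. A rational symplectic basis identifies $H_\R$ with $\R^g\times\R^g$. On the universal cover of $S(\C)$ we then have a period matrix $\tau$ with $Y=\Im\tau>0$, and
\[
A_s=\C^g/\Pi(s)H_\Z,\qquad \Pi=(1,\tau).
\]
The section $P$ lifts to a holomorphic map $p$ to $\C^g$. Its \emph{Betti map} is the real-analytic map $b=(b',b'')$ to $H_\R$ defined by $p=\Pi b$. Explicitly,
\begin{equation}\label{eq betti}
b''=Y^{-1}\Im p,\qquad b'=\Re p-(\Re\tau)\,b''.
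\end{equation}
Deck transformations act on $b$ by affine maps whose linear part is the monodromy. Hence $db$ is a $1$-form on $S(\C)$ with values in $\cH_\R$, and the translation parts define a class $[P]\in H^1(S(\C),\cH_\Z)$. The Hodge filtration is $F^0=\ker(\Pi:H_\C\to\C^g)$. Since $p$ and $\Pi$ are holomorphic,
\begin{equation}\label{eq antihol}
\text{all antiholomorphic derivatives of $b$ of positive order lie in }F^0.
\end{equation}

The \emph{Betti form} $\omega$ is a closed semipositive $(1,1)$-form on $A(\C)$. It restricts to the invariant representative of $c_1(L)$ on each fiber, and in Betti coordinates it is a constant multiple of $\langle\,,\rangle$. In particular it is invariant under translation by the holomorphic sections $s\mapsto\Pi(s)c$, for $c\in H_\R$. In terms of the coordinate $u\in\C^g$ we have, up to positive constant factors,
\begin{equation}\label{eq omega}
\omega=dd^c\big({}^t(\Im u)\,Y^{-1}(\Im u)\big)=i\,{}^t\xi\wedge Y^{-1}\ol\xi,\qquad \xi=du-d\tau\,Y^{-1}\Im u .
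\end{equation}
Put $\beta=P^*\omega$. The kernel of $\beta$ is that of $db$, so $P$ is non-degenerate exactly when $\beta^d\not\equiv0$. Algebraic criteria for this are given in \cite{gao}, and for arbitrary normal functions in \cite{gz}.

\subsection{Nilpotent orbits}\label{sect orbit}
(cf. \cite{saito}, \cite[\S4]{bbkt}.)

Let $S$ be the complement of a normal crossing divisor in a smooth variety $\ol S$, and let $o\in\ol S(\C)$ be a boundary point with unipotent local monodromy. Choose coordinates $(q_1,\dots,q_j,t)$ on a polydisc around $o$, where $t\in\C^{d-j}$ and the boundary is $q_1\cdots q_j=0$. Write $q_a=\exp(2\pi iz_a)$ and $z_a=x_a+iy_a$. We call $j$ the \emph{depth} of $o$. The images of the logarithms of the local monodromies span a rational isotropic subspace $W_{-2}\subset H_\R$, whose dimension $r$ is the \emph{toric rank} at $o$. We choose the symplectic basis so that $W_{-2}$ is spanned by its first $r$ vectors.

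The normal function defined by $P$ is admissible, and this gives
\begin{equation}\label{eq local}
\tau=\sum_{a=1}^j z_a\begin{pmatrix}Q_a&0\\0&0\end{pmatrix}+\tau_0(q,t),\qquad p=\sum_{a=1}^j z_a\begin{pmatrix}c_a\\0\end{pmatrix}+p_0(q,t).
\end{equation}
Here the $Q_a$ are rational positive semi-definite $r\times r$ matrices with positive definite sum, and $c_a\in Q_a\Q^r$. The functions $\tau_0$ and $p_0$ are holomorphic on the whole polydisc, and the lower right block of $\tau_0$ of size $g-r$ has positive definite imaginary part. The \emph{nilpotent orbit} $(\tau_\nil,p_\nil)$ is obtained by setting $q=0$ in $\tau_0$ and $p_0$. For large $y_a$ and small $t$ it has a Betti map $b_\nil$, given by \eqref{eq betti}, and a Betti form $\beta_\nil$.

\begin{defn}\label{def nondeg}
The section $P$ is \emph{non-degenerate at $o$} if $b_\nil$ is somewhere an immersion.
\end{defn}

Fix a small $t_0>0$. For large $y$, let $B_y\subset S(\C)$ be the polydisc
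\[
|z_a-iy|<\tfrac14\quad(1\leq a\leq j),\qquad |t_l|<t_0\quad (1\leq l\leq d-j),
\]
and let $2B_y$ be the concentric polydisc of twice the size in the coordinates $(z,t)$. We write $F_1\lesssim F_2$ if $F_1\leq y^CF_2$ for all large $y$, where $C$ is a constant.

\begin{lemma}\label{lem orbit}
On $2B_y$ we have the following.
\begin{enumerate}
\item The functions $\tau$, $p$, $Y^{-1}$, $b$, $b_\nil$ and their derivatives of any fixed order are $\lesssim1$.
\item The function $b-b_\nil$ and its derivatives of any fixed order are $O(e^{-y})$.
\item Modulo $W_{-2}$, the map $b_\nil$ is independent of $x_1,\dots,x_j$.
\end{enumerate}
Moreover, if $P$ is non-degenerate at $o$, then $\int_{B_y}\beta^d\gtrsim1$. In particular $P$ is non-degenerate.
\end{lemma}

\begin{proof}
By \eqref{eq local}, the matrices $Y$ and $\Im\tau_\nil$ are bounded below by a positive constant and above by $O(y)$. Since $q_a=O(e^{-2\pi y})$, (1) and (2) follow from \eqref{eq betti}. The imaginary parts of $\tau_\nil$ and $p_\nil$ do not involve the $x_a$, and their real parts involve them only in the first $r$ rows. This gives (3).

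The density of $\beta_\nil^d$ has the form $F/\det(\Im\tau_\nil)^C$, where $F$ is a polynomial in the $x_a$ and $y_a$ with coefficients real-analytic in $t$. Non-degeneracy at $o$ says that $F\neq0$. Translation in the $y_a$ does not change the homogeneous part of $F$ of top degree, and all norms on polynomials of bounded degree are equivalent. So $\int_{B_y}|F|$ is bounded below independently of $y$. By (1) and (2) the densities of $\beta^d$ and $\beta^d_\nil$ differ by $O(e^{-y/2})$, and the last assertion follows.
\end{proof}

\subsection{Boundary divisors}\label{sect divisor}

Suppose now that $j=1$. After replacing $P$ by a multiple and subtracting a period from $p$, we may assume $c_1=0$. Write
\[
\tau_0(0,t)=\begin{pmatrix}\tau_T&{}^t\eta\\ \eta&\tau_B\end{pmatrix},\qquad p_0(0,t)=\begin{pmatrix}p_T\\p_B\end{pmatrix}.
\]
These describe the reduction $G$ of $A$ along the boundary divisor $D$, together with the limit $P_0\in G$ of $P$. The abelian quotient $B$ of $G$ has period matrix $\tau_B$, the columns of $\eta$ give the extension class up to isogeny, and $p_B$ gives the image $P_B$ of $P_0$ in $B$. Put
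\[
\ell=\Im p_T-{}^t(\Im\eta)(\Im\tau_B)^{-1}\Im p_B,\qquad h=\Im\tau_T-{}^t(\Im\eta)(\Im\tau_B)^{-1}\Im\eta .
\]
The vector $\ell(t)\in\R^r$ vanishes exactly when $p_0(0,t)$ is a real combination of the periods of $G_t$, that is, when $P_0(t)$ is in the maximal compact subgroup of $G_t(\C)$.

\begin{lemma}\label{lem criterion}
Suppose that $\ell\not\equiv0$. Then $P$ is non-degenerate at $o$ in each of the following cases:
\begin{enumerate}
\item $d=1$;
\item $P_B$ is non-degenerate over $D$;
\item $r=1$ and the extension class is non-degenerate over $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Split $b_\nil$ into its toric coordinates $b'_T,b''_T\in\R^r$ and its abelian coordinates $b_B\in\R^{2g-2r}$. Solving $p_\nil=\Pi_\nil b_\nil$ gives
\begin{equation}\label{eq explicit}
b''_T=(y_1Q_1+h)^{-1}\ell,\qquad b_B=b(p_B)-b(\eta)\,b''_T,\qquad \partial b'_T/\partial x_1=-Q_1b_T'',
\end{equation}
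where $b(p_B)$ and $b(\eta)$ are Betti coordinates with respect to $\tau_B$. Where $\ell\neq0$, the derivative of $b_\nil$ in $x_1$ is a non-zero vector of $W_{-2}$. So it suffices to show that $(y_1,t)\mapsto(b''_T,b_B)$ is generically an immersion. This map is analytic in $(1/y_1,t)$ up to $1/y_1=0$. Its differential there is block triangular, with diagonal blocks $Q_1^{-1}\ell$ and $db(p_B)$, which settles (1) and (2). In case (3) we use $(b''_T,t)$ as coordinates. At a point $t$ where $db(\eta)$ is injective, so is $db(p_B)-b_T''\,db(\eta)$ for all but finitely many values of $b_T''\in\R$.
\end{proof}

\section{Density of multiples of the Betti map}

\subsection{Balanced sections}

Let $P$ be non-degenerate. For $s$ in the universal cover of $S(\C)$, let $T_s\subset H_\R$ be the image of $db$ at $s$. For a real subspace $U\subset H_\R$, let $i(U)$ be the value of $\dim(U\cap T_s)$ outside a proper analytic subset. Thus $2d-i(U)$ is the generic rank of $b$ modulo $U$.

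\begin{defn}
The section $P$ is \emph{balanced} if it is non-degenerate and $i(U)\leq\frac dg\dim U$ for every real subspace $U\subset H_\R$.
\end{defn}

The proof of the next lemma is the submodularity argument of Aka--Breuillard--Rosenzweig--de Saxc\'e \cite{abrs}.

\begin{lemma}\label{lem irreducible}
If $\cH_\R$ is irreducible, then every non-degenerate section is balanced.
\end{lemma}

\begin{proof}
We have $i(U+U')+i(U\cap U')\geq i(U)+i(U')$. Hence the sum of two subspaces maximizing $i(U)/\dim U$ also maximizes it, and there is a largest such subspace. It is stable under monodromy, so it is $H_\R$. The maximum is therefore $d/g$.
\end{proof}

\begin{lemma}\label{lem transvection}
If the geometric generic fiber of $A$ is simple and $A$ has toric rank one along a boundary divisor, then $\cH_\C$ is irreducible.
\end{lemma}

\begin{proof}
The local system $\cH_\C$ is semisimple \cite[4.2.6]{deligne}. The logarithm of the local monodromy has rank one, so it is non-zero on exactly one summand of a decomposition into irreducibles. This summand is therefore an isotypic component. It is generated by the image of the logarithm, so it is defined over $\Q$. A rational isotypic component is a subvariation of Hodge structures \cite[\S4.2]{deligne}, and by simplicity it is everything.
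\end{proof}

Over curves no irreducibility is needed. We say that $P$ \emph{spans} if the image of $b$ lies in no affine hyperplane of $H_\R$.

\begin{lemma}\label{lem spans}
A generating section either spans or has a height gap.
\end{lemma}

\begin{proof}
Let $U$ be the direction of the affine span of the image of $b$, and suppose $U\neq H_\R$. Then $U$ is stable under monodromy and $[P]$ vanishes in $H^1(\cH_\R/U)$. By semisimplicity, the left ideal
\[
I=\{e\in\End(\cH_\Q)\mid e[P]=0\}
\]
is non-zero. As $[P]$ is a Hodge class, $I$ is a sub-Hodge structure of $\End(\cH_\Q)$. The common kernel of its elements is then a proper subvariation $\cH'\subset\cH_\Q$. The quotient $\cH_\Q/\cH'$ is a direct summand of a power of $\cH_\Q$ through a basis of $I$, so $[P]$ vanishes in its cohomology.

Let $P'$ be the image of $P$ in the corresponding non-zero quotient of $A$. Its class is torsion, so by the theorem of the fixed part a multiple of $P'$ is a constant point of a constant abelian subscheme. This point is not torsion, because $P$ is generating. Hence $\hat h(P'(s))$ is a positive constant, and $\hat h(P(s))$ is bounded below.
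\end{proof}

\begin{lemma}\label{lem curve balanced}
If $d=1$ and $P$ spans, then $P$ is balanced.
\end{lemma}

\begin{proof}
The map $b$ is not constant and the kernel of $db$ is a complex subspace, so $P$ is non-degenerate. If $i(U)=2$, then $b$ is constant modulo $U$, so $U=H_\R$.

If $i(U)=1$ we must show that $\dim U\geq g$. Near a general point, $b$ modulo $U$ is a composition $\gamma\circ\varphi$, with $\varphi$ a real-analytic submersion to $\R$ and $\gamma$ an analytic arc in $H_\R/U$. Since $P$ spans, the derivatives of $\gamma$ at a point span $H_\R/U$. Since $\partial\varphi/\partial\ol s\neq0$, the derivatives $\partial^l(\gamma\circ\varphi)/\partial\ol s^{\,l}$ for $l\geq1$ have the same complex span. By \eqref{eq antihol}, the $g$-dimensional space $F^0$ surjects onto $H_\C/U_\C$, as required.
\end{proof}

\subsection{Non-divergence}

\begin{prop}\label{prop dense}
Let $P$ be balanced, with $d<g$. There are a constant $C$ and a coordinate ball $\Delta\subset S(\C)$, on whose closure $\beta$ is positive definite, with the following property. For each $\rho\geq1$, the set of $s\in\Delta$ such that the ball of radius $C\rho^{g-d}$ in $T_s$ is $C\rho^{-d}$-dense in $H_\R/H_\Z$ has at least half the measure of $\Delta$.
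\end{prop}

\begin{proof}
We use the following form of \cite[Proposition 3.4 and Theorem 5.2]{km}. Let $\mathcal V$ be a finite-dimensional space of real-analytic functions near a point of $\R^{2d}$, let $\Delta$ be a small enough ball around this point, and let $c>0$. Then there is $c'>0$ with the following property. Let $s\mapsto\phi_s\in\SL(H_\R)$ be a map all of whose minors lie in $\mathcal V$. Suppose that $\sup_{s\in\Delta}\|\phi_s\mathbf v\|\geq c$ for every non-zero decomposable $\mathbf v\in\bigwedge^lH_\Z$ and every $l\geq1$. Then, for $s$ in a subset of $\Delta$ of at least half its measure, every non-zero vector of $\phi_sH_\Z$ has length at least $c'$.

Near a point where $b$ is an immersion, choose $\upsilon_s\in\SL(H_\R)$ depending analytically on $s$ and sending $T_s$ to the first factor of $H_\R=\R^{2d}\times\R^{2g-2d}$. Let $a_\rho$ act by $\rho^{-(g-d)}$ on the first factor and by $\rho^d$ on the second. We take $\phi_s=a_\rho\upsilon_s$, and $\mathcal V$ the span of the minors of $\upsilon_s$.

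Let $\mathbf v\in\bigwedge^lH_\R$ be decomposable of norm one, corresponding to a subspace $U$, and put $i=i(U)$. For general $s$, the vector $\upsilon_s\mathbf v$ has a non-zero component in $\bigwedge^i\R^{2d}\otimes\bigwedge^{l-i}\R^{2g-2d}$. On this space $a_\rho$ acts by $\rho^{ld-ig}$, and $ld-ig\geq0$ because $P$ is balanced. So the projection of $\upsilon_s\mathbf v$ to the sum of the non-contracted eigenspaces is not identically zero on $\Delta$. By compactness of the Grassmannian, its supremum is bounded below independently of $\mathbf v$. The hypothesis above therefore holds with $c$ independent of $\rho$.

A lattice of fixed covolume without short vectors has bounded covering radius. Thus for half of the $s\in\Delta$, the image under $\phi_s^{-1}$ of a ball of fixed radius surjects onto $H_\R/H_\Z$. This is the assertion.
\end{proof}

\section{Heights and small points}

\subsection{Adelic line bundles}\label{sect adelic}
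(cf. \cite{yz}.)

Let $K\subset\C$ be a number field over which $S$, $A$, $L$ and $P$ are defined. By \cite[Theorem 6.1.3]{yz}, $L$ extends to a nef adelic line bundle $\ol L$ on $A$. It induces the canonical metrics on the fibers, its height function is $\hat h$, and its curvature on $A(\C)$ is $\omega$. For a positive integer $\lambda$ we put
\[
\ol N=\ol L+\lambda\,\pi^*P^*\ol L,\qquad \Omega=\omega+\lambda\,\pi^*\beta,\qquad \nu=\dim A=g+d .
\]
Then $\ol N$ is nef with curvature $\Omega$. We write $N$ for the underlying line bundle, and $\widetilde N^\nu$ for the geometric self-intersection number. We use two further results from \cite{yz}.
\begin{enumerate}
\item[(a)] For a nef adelic line bundle on a quasi-projective variety, the integral of the top power of the curvature is at most the geometric self-intersection number \cite[Lemma 5.4.4]{yz}.
\item[(b)] For $\epsilon>0$, let $\Gamma(k,\epsilon)$ be the set of sections of $kN$ over $K$ of norm at most $1$ at all non-archimedean points and at most $e^{k\epsilon}$ at all archimedean points. Then
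\[
\liminf_{k\to\infty}\frac{\log\#\Gamma(k,\epsilon)}{k^{\nu+1}}\geq\frac{\epsilon\,\widetilde N^\nu}{\nu!}.
\]
This is the arithmetic Hilbert--Samuel formula \cite[Theorems 5.2.1 and 5.2.2]{yz} for $\ol N$ with its archimedean metrics scaled by $e^{-\epsilon}$, combined with $\ol N^{\nu+1}\geq0$.
\end{enumerate}

\begin{lemma}\label{lem mass}
Let $P$ be non-degenerate. There are constants $c,C>0$ independent of $\lambda$ such that $c\lambda^d\leq\widetilde N^\nu\leq C\lambda^d$. Every non-zero $f\in\Gamma(k,\epsilon)$ satisfies
\[
\int_{\dv f}\Omega^{\nu-1}\leq Ck\lambda^d .
\]
\end{lemma}

\begin{proof}
The number $\widetilde N^\nu$ is a polynomial in $\lambda$ of degree at most $d$. By (a) it is at least $\lambda^d\int\omega^g\wedge\pi^*\beta^d$, and this integral is positive. The geometric adelic divisor of $f$ is effective. On projective models, it therefore dominates the closure of $\dv f$ up to a multiple of a fixed boundary divisor, and this multiple tends to zero. Intersecting with nef approximations of $\widetilde N$ and passing to the limit, we see that $\dv f$ has degree at most $k\widetilde N^\nu$ with respect to $\widetilde N$. We conclude by applying (a) to the components of $\dv f$.
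\end{proof}

A sequence in $S(\Qb)$ is \emph{generic} if every proper closed subset contains only finitely many of its terms. If $P$ has no height gap, there is a generic sequence $(s_i)$ with $\hat h(P(s_i))\to0$.

\begin{thm}[Dimitrov--Gao--Habegger \cite{dgh1}, K\"uhne \cite{k1}; see also {\cite[\S6.2]{yz}}]\label{thm equi}
Let $P$ be non-degenerate, and let $(s_i)$ be a generic sequence with $\hat h(P(s_i))\to0$. Then the $s_i$ have bounded Weil height in a projective embedding of $S$. Their $\mathrm{Gal}(\Qb/K)$-orbits equidistribute in $S(\C)$ to the probability measure proportional to $\beta^d$.
\end{thm}

\subsection{A Liouville inequality}

On a complex fiber of $A$, we measure distances with the flat metric given by the Riemann form of $L$. The point of the next lemma is that the constant $C$ multiplies the order of vanishing $m$, and not the degree $k$.

\begin{lemma}\label{lem liouville}
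Let $\Sigma\subset S(\Qb)$ be a set of bounded height. There is a constant $C$, independent of $\lambda$, with the following property. Let $F\supset K$ be a number field, $s\in\Sigma\cap S(F)$ and $x\in A_s(F)$. Let $f$ be a section of $kN$ on $A_s$, defined over $F$ and of norm at most $1$ at all finite places. Suppose that $f$ vanishes to order exactly $m$ at $x$. Then for $0<\rho\leq1$,
\[
\frac1{[F:\Q]}\sum_{\sigma:F\to\C}\log\sup_{B_\sigma(x,\rho)}\|f\|_\sigma\ \geq\ -k\,h_{\ol N}(x)-m\log\frac1\rho-Cm-2k\rho^2,
\]
where $B_\sigma(x,\rho)$ is the ball of radius $\rho$ around $x$ in the complex fiber at $\sigma$.
\end{lemma}

\begin{proof}
We are free to enlarge $F$. So we may assume that $A_s$ is semistable and has a Moret-Bailly model to which $x$ extends \cite[\S4.3]{bost}. This is a smooth group scheme over $\mathcal O_F$ with a line bundle inducing the canonical metrics of $L$. Its Lie algebra and the Riemann forms make $\Lie A_s$ a hermitian vector bundle, of degree $-h_{\mathrm{Fal}}(A_s)+O(1)$. By a theorem of Bost, the maximal slope of its dual is at most $(g+1)h_{\mathrm{Fal}}(A_s)+O(1)$; see \cite{gaudron}. These constants depend only on $g$ and the degree of $L$. The Faltings height is bounded on $\Sigma$ \cite[\S V.4]{fc}, so all slopes of $\Lie A_s$ are bounded. By the absolute Siegel lemma \cite{rt}, after enlarging $F$ again there is a basis $e_1,\dots,e_g$ of $\Lie A_s$ with $\sum_v\log\|e_l\|_v\leq C$ for each $l$. Here and below, sums over places carry the usual normalized weights.

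The leading term $J$ of $f$ at $x$ is a non-zero homogeneous polynomial of degree $m$ on $\Lie A_s$, with values in the fiber of $kN$ at $x$. Let $\|J\|_v$ be its supremum on the unit ball. At a finite place we have $\|J\|_v\leq1$, because the model is smooth and $f$ is integral on it. At a complex place, the pullback of $L$ to $\Lie A_s$ by the exponential map centered at $x$ has a holomorphic frame of norm $\exp(-\pi\|u\|^2/2)$. Cauchy's inequality then gives
\[
\|J\|_\sigma\leq\rho^{-m}e^{2k\rho^2}\sup_{B_\sigma(x,\rho)}\|f\|_\sigma .
\]
Let $a$ be a non-zero coefficient of $J$ in the basis $(e_l)$, belonging to the monomial with exponents $(m_l)$. Then $\|a\|_v\leq\|J\|_v\prod_l\|e_l\|_v^{m_l}$, with an extra factor $g^m$ at archimedean places. As $\sum_v\log\|a\|_v=-kh_{\ol N}(x)$, the lemma follows.
\end{proof}

\subsection{Degenerating sections have a height gap}

\begin{thm}\label{thm main}
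Let $P\in A(S)$ be balanced, with $d<g$. Suppose that $P$ is non-degenerate at a boundary point of depth $j$ and toric rank $r$, and that
\[
rd<jg .
\]
Then $P$ has a height gap.
\end{thm}

\begin{proof}[Proof of Theorems \ref{thm rank one} and \ref{thm curves}]
In Theorem \ref{thm rank one} we have $j=r=1$, and $P$ is balanced by Lemmas \ref{lem orbit}, \ref{lem irreducible} and \ref{lem transvection}. In Theorem \ref{thm curves} we have $j=d=1$ and $r<g$. A multiple of $P$ is non-degenerate at the given point by Lemma \ref{lem criterion}. By Lemmas \ref{lem spans} and \ref{lem curve balanced}, it is either balanced or already has a height gap.
\end{proof}

\section{Proof of Theorem \ref{thm main}}

\subsection{Parameters}

For $\alpha>0$ put
\[
\theta=\alpha\,(2g-2d+j-r)-(2d-j).
\]
At $\alpha=d/(g-d)$ this equals $(jg-rd)/(g-d)$, which is positive. We may therefore fix a rational $\alpha$ with $0<\alpha<d/(g-d)$ and $\theta>0$. We then fix $0<\kappa<1$ such that
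\begin{equation}\label{eq kappa}
(\alpha+\kappa)(g-d)<(1-\kappa)\,d,
\end{equation}
and an integer $E\geq\alpha+4$. Let $R$ be a large integer such that $R^\alpha$ is an integer, and set
\[
n=R^E,\qquad \delta=R/n,\qquad w=R^{-\alpha},\qquad \lambda=(w/\delta)^2,\qquad y=2E\log R .
\]
We use this $\lambda$ in the definition of $\ol N$ and $\Omega$. Roughly speaking, a ball of radius $w$ for $\Omega$ then has radius $w$ in the fiber and $\delta$ in the base. Over a base ball of radius $\delta$, the Betti coordinates of $nP$ move by about $R$. We also need the slightly smaller scales
\[
w_0=R^{-\kappa}w,\qquad \delta_0=R^{-\kappa}\delta .
\]
The positive constants $c$ and $C$ may change from line to line. They and the exponents implicit in $\lesssim$ are independent of $R$ and $k$. Note that $\lesssim$ now hides only a power of $\log R$.

\subsection{The auxiliary section}

Let $\cT\subset A(\C)$ be the union, over $s\in B_y$, of the balls of radius $w$ around $nP(s)$ in $A_s$.

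\begin{lemma}\label{lem cover}
There is a family of $\lesssim\lambda^dw^{-2\nu}R^{-\theta}$ holomorphic maps $\Phi$ from the polydisc of radius $2$ in $\C^\nu$ to $A(\C)$ such that
\begin{enumerate}
\item the images of the unit polydisc cover $\cT$;
\item each $\Phi^*\ol N$ has a holomorphic frame of norm $e^{-\varphi}$, with $|\varphi|\lesssim w^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cover $B_y$ by $O(\delta^{-2d})$ polydiscs $B'$ of radius $\delta$ in the coordinates $(z,t)$, whose doubles lie in $2B_y$. By Lemma \ref{lem orbit}, the map $nb_\nil$ modulo $W_{-2}$ depends on only $2d-j$ real variables, and has Lipschitz constant $\lesssim n$. So its image on $B'$ is covered by $\lesssim(R/w)^{2d-j}$ balls of radius $w$. Since $W_{-2}$ is rational, its image in $H_\R/H_\Z$ is a fixed compact torus of dimension $r$, which is covered by $O(w^{-r})$ balls of radius $w$. Finally $|nb-nb_\nil|\leq Cne^{-y}\leq w$. Hence the image of $nb(B')$ in $H_\R/H_\Z$ is covered by
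\[
\lesssim(R/w)^{2d-j}\,w^{-r}
\]
balls of radius $w$.

To each $B'$ and each center $\mathbf c\in H_\R$ of such a ball, attach the map
\[
\Phi(s,u)=\big(s,\ \Pi(s)\mathbf c+u\big),\qquad s\in2B',\quad |u_l|<2y^Cw,
\]
and rescale its domain to a polydisc of radius $2$. By Lemma \ref{lem orbit}(1), the Betti norm, the Riemann norm and the Euclidean norm of $u$ agree up to powers of $y$. So (1) holds for a suitable $C$. The number of maps is
\[
\lesssim\delta^{-2d}R^{2d-j}w^{-(2d-j+r)}=\lambda^dw^{-2\nu}\cdot R^{2d-j}w^{2g-2d+j-r}=\lambda^dw^{-2\nu}R^{-\theta}.
\]

Translation by $\Pi(s)\mathbf c$ preserves $\omega$. So $\Phi^*\omega$ has the potential displayed in \eqref{eq omega}, which is $\lesssim w^2$. The form $\beta$ has a potential on $2B_y$ whose second derivatives are $\lesssim1$. Subtracting its first-order Taylor polynomial at the center of $B'$, which is pluriharmonic, we get a potential for $\lambda\beta$ on $2B'$ of size $\lesssim\lambda\delta^2=w^2$. On a polydisc, any potential for the curvature of a hermitian line bundle is the weight of a holomorphic frame. This proves (2).
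\end{proof}

\begin{prop}\label{prop auxiliary}
If $R$ is large enough, then for all large $k$ there is a non-zero $f\in\Gamma(k,w^2R^{-\theta/2})$ such that $\|f\|\leq e^{-kw^2}$ on $\cT$.
\end{prop}

\begin{proof}
Put $\epsilon=\frac12w^2R^{-\theta/2}$. By \S\ref{sect adelic}(b) and Lemma \ref{lem mass}, for large $k$ we have
\begin{equation}\label{eq many}
\log\#\Gamma(k,\epsilon)\geq c\,\lambda^dw^2R^{-\theta/2}\,k^{\nu+1}.
\end{equation}

For $T\geq1$, the holomorphic functions bounded by $1$ on the polydisc of radius $2$ in $\C^\nu$ can be sorted into $\exp(CT^{\nu+1})$ classes, so that two functions in the same class differ by at most $e^{-T}$ on the unit polydisc. Indeed, it suffices to record the Taylor coefficients of degree $O(T)$ with precision $e^{-O(T)}$.

In the frames of Lemma \ref{lem cover}, an element of $\Gamma(k,\epsilon)$ pulls back to functions bounded by $\exp(y^Ckw^2)$. We apply the preceding remark with $T=3y^Ckw^2$ to each map $\Phi$. This sorts $\Gamma(k,\epsilon)$ into classes, within which any two sections differ by at most $e^{-kw^2}$ in norm on $\cT$. The logarithm of the number of classes is
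\[
\lesssim\lambda^dw^{-2\nu}R^{-\theta}\,(kw^2)^{\nu+1}=\lambda^dw^2R^{-\theta}\,k^{\nu+1}.
\]
For large $R$ this is smaller than \eqref{eq many}, so two distinct sections lie in the same class. Their difference belongs to $\Gamma(k,2\epsilon)$ as soon as $e^{k\epsilon}\geq2$.
\end{proof}

\subsection{The multiplicity estimate}

\begin{prop}\label{prop multiplicity}
Let $R$ be large enough. If a non-zero $f\in\Gamma(k,\epsilon)$ has multiplicity $m$ along the subvariety $nP(S)\subset A$, then $m\leq Ckw_0^2$.
\end{prop}

\begin{proof}
Apply Proposition \ref{prop dense} with $\rho$ defined by $C\rho^{-d}=w_0/2$. By \eqref{eq kappa} we have $\rho^{g-d}=o(R^{1-\kappa})=o(n\delta_0)$. On a ball of radius $\delta_0$ centered in $\Delta$, the map $nb$ differs from its affine approximation by $O(n\delta_0^2)=O(R^{2-E})=o(w_0)$. Hence, for half of the $s\in\Delta$, the image under $nb$ of the ball of radius $\delta_0$ around $s$ is $w_0$-dense in $H_\R/H_\Z$.

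Let $C_1$ be a large constant. Among these $s$, choose at least $c\delta_0^{-2d}$ points which are $C_1\delta_0$-separated. Choose also at least $cw_0^{-2g}$ points of $H_\R/H_\Z$ which are $C_1w_0$-separated. For each pair consisting of one point of each kind, there is a point $s'$ within $\delta_0$ of the first such that $\mathbf c=nb(s')$ is within $w_0$ of the second. Consider the chart
\[
\Psi(\zeta,u)=\big(s'+\delta_0\zeta,\ \Pi(s'+\delta_0\zeta)\,\mathbf c+w_0u\big),
\]
defined on the unit ball of $\C^d\times\C^g$. It is centered at the point $nP(s')$. If $C_1$ is large enough, these charts are embeddings with disjoint images.

By \eqref{eq omega} and translation invariance, $\Psi^*\omega$ is given by $\xi=w_0\,du+O(w_0\delta_0)\,d\zeta$. The form $\beta$ is positive definite near the closure of $\Delta$, and $\lambda\delta_0^2=w_0^2$. Therefore $\Psi^*\Omega$ is at least $cw_0^2$ times the Euclidean K\"ahler form. The divisor of $f$ has multiplicity at least $m$ at the center of the chart. By Lelong's inequality, its part in the chart contributes at least $c\,m\,w_0^{2\nu-2}$ to $\int_{\dv f}\Omega^{\nu-1}$. Summing over the charts and using Lemma \ref{lem mass}, we obtain
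\[
Ck\lambda^d\ \geq\ c\,m\,w_0^{2\nu-2}\,\delta_0^{-2d}\,w_0^{-2g}=c\,m\,w_0^{-2}\lambda^d .\qedhere
\]
\end{proof}

\subsection{Conclusion}

Suppose that $P$ has no height gap, and choose a generic sequence $(s_i)$ with $\hat h(P(s_i))\to0$. By Theorem \ref{thm equi} it has bounded height, so Lemma \ref{lem liouville} applies to it with a constant independent of $R$.

Fix a large $R$, then $k$ and $f$ as in Proposition \ref{prop auxiliary}. Let $m$ be the multiplicity of $f$ along $nP(S)$. As $nP$ is a section of the smooth morphism $\pi$, the restriction of $f$ to $A_s$ has order exactly $m$ at $nP(s)$ for all $s$ in a dense open subset of $S$. This includes $s_i$ for all large $i$. Moreover
\[
h_{\ol N}\big(nP(s_i)\big)=(n^2+\lambda)\,\hat h(P(s_i))\longrightarrow0 .
\]

Let $\mu_i$ be the proportion of the complex embeddings of $K(s_i)$ which are the identity on $K$ and send $s_i$ into $B_y$. By Theorem \ref{thm equi} and Lemma \ref{lem orbit},
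\[
\liminf_{i\to\infty}\mu_i\geq y^{-C}.
\]
At these embeddings, the ball of radius $w_0$ around $nP(s_i)$ lies in $\cT$, where $\|f\|\leq e^{-kw^2}$. At every other embedding we have $\|f\|\leq\exp(kw^2R^{-\theta/2})$. Lemma \ref{lem liouville} with $\rho=w_0$ thus gives
\[
kw^2R^{-\theta/2}-\mu_i\,kw^2\ \geq\ -k(n^2+\lambda)\,\hat h(P(s_i))-m\log\frac1{w_0}-Cm-2kw_0^2 .
\]
We let $i\to\infty$, bound $m$ by Proposition \ref{prop multiplicity}, and divide by $kw^2$. The result is
\[
(2E\log R)^{-C}\ \leq\ R^{-\theta/2}+CR^{-2\kappa}\log R .
\]
This is false for large $R$, and Theorem \ref{thm main} is proved. \qed

\section{Rational and elliptic bases}

\subsection{A vanishing theorem}

Let $S$ be a complex curve with smooth completion $\ol S$, let $A\to S$ be an abelian scheme and let $P\in A(S)$. Call a point of $\ol S$ \emph{active} if $A$ has semistable reduction $G$ there and a multiple of $P$ specializes to a point of $G(\C)$ outside the maximal compact subgroup. In the notation of \S\ref{sect divisor}, this means $\ell\neq0$.

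The next proposition shows that active points must exist when the genus is small. For elliptic surfaces, Ulmer--Urz\'ua \cite{uu} constrain the derivative of the Betti map by counting its zeros. In higher rank we use Stokes' theorem.

\begin{prop}\label{prop active}
Suppose that $g\geq2$ and that $P$ spans. Then no non-zero holomorphic vector field on $\ol S$ vanishes at all the active points and all the points of non-semistable reduction.
\end{prop}

\begin{proof}
Let $\mathcal X$ be such a vector field, and remove its zeros from $S$. Then $v=db(\mathcal X)$ is a smooth section of $\cH_\C$ over $S$. In a local coordinate $s$ with $\mathcal X=\partial/\partial s$ we have $v=b_s$. The polarization is flat and alternating, and $b_{s\ol s}$ is real. Therefore
\begin{equation}\label{eq stokes}
d\langle v,d\ol v\rangle=\big(\langle b_{ss},\ol{b_{ss}}\rangle-\langle b_{s\ol s},b_{s\ol s}\rangle\big)\,ds\wedge d\ol s=\langle b_{ss},\ol{b_{ss}}\rangle\,ds\wedge d\ol s .
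\end{equation}
By \eqref{eq antihol}, $b_{ss}$ lies in $\ol{F^0}$, on which the hermitian form $i\langle u,\ol u\rangle$ is definite.

We claim that the integral of $\langle v,d\ol v\rangle$ over a small circle around a point of $\ol S\setminus S$ tends to zero with the radius. Granting this, Stokes' theorem and \eqref{eq stokes} give $b_{ss}\equiv0$. As $b$ is real, it is then locally a linear combination of $1$, $\Re s$, $\Im s$ and $|s|^2$ with coefficients in $H_\R$. Its affine span has dimension at most $3<2g$, a contradiction.

To prove the claim, we may pass to a local ramified cover on which $A$ is semistable and replace $P$ by a multiple. We are then in the situation of \S\ref{sect divisor}, with coordinate $q=\exp(2\pi iz)$ and $z=x+iy$. It suffices to show that $v=O(1)$ and $\partial v/\partial x=O(1/y)$ as $y\to\infty$, uniformly for $0\leq x\leq1$.

Let $\Pi^{-1}:\C^g\to H_\R$ be the real-linear map given by \eqref{eq betti}. By \eqref{eq local}, the matrix $Y^{-1}$ converges as $y\to\infty$, with error $O(1/y)$, and its first $r$ rows are $O(1/y)$. It follows that $\Pi^{-1}$ is bounded and that its derivatives in $x$ and $y$ of any fixed positive order are $O(1/y)$. The same is then true of $b=\Pi^{-1}p$, since $p$ is holomorphic in $q$.

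If $\mathcal X$ vanishes at the point, it is $\partial/\partial z$ times a holomorphic function of $q$, and the claim follows.

Otherwise the point is semistable and not active, no cover is needed, and $\mathcal X$ is $\partial/\partial q$ times a holomorphic function of $q$. Since $\ell=0$, \eqref{eq betti} and \eqref{eq explicit} show that $b_\nil$ is a constant $b_\infty$ with $b''_T=0$. So $p-\Pi b_\infty$ is a holomorphic function $\phi(q)$ with $\phi(0)=0$, and $b=b_\infty+\Pi^{-1}\phi(q)$. We differentiate using $\partial/\partial q=(2\pi iq)^{-1}\partial/\partial z$. The term in which the derivative falls on $\Pi^{-1}$ is $O(1/y)$, as is its derivative in $x$. The term in which it falls on $\phi$ is bounded, and its derivative in $x$ is $O(1/y)$. This proves the claim.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Theorem \ref{thm pencils}]
By Lemma \ref{lem spans} we may assume that $P$ spans. In both cases there is a non-zero holomorphic vector field on $\ol S$ vanishing at all the exceptional points. By Proposition \ref{prop active}, some active point is not exceptional. Theorem \ref{thm curves} applies at that point.
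\end{proof}

\begin{proof}[Proof of Corollary \ref{cor projective}]
By Lemma \ref{lem transvection}, $\cH_\C$ is irreducible. In particular $A$ has no fixed part, so a non-torsion section $P$ has non-torsion class $[P]$. Let $\Lambda\subset\bP^d_\C$ be a general line. The map $\pi_1(\Lambda\cap S)\to\pi_1(S)$ is surjective. So on $\Lambda\cap S$ the monodromy is still irreducible and the class of $P$ is still not torsion. The direction of the affine span of the Betti map on $\Lambda\cap S$ is thus non-zero and stable under monodromy, which shows that the restriction of $P$ spans.

The line meets the boundary transversally at general points of its components, where the reduction is semistable. By Proposition \ref{prop active}, one of these points is active. Hence $\ell\not\equiv0$ on the corresponding component, and a multiple of $P$ is non-degenerate there by Lemma \ref{lem criterion}(3). We conclude by Theorem \ref{thm rank one}.
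\end{proof}

\end{document}
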